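\documentclass{amsproc}

\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]

\def\Real{\mathbb{R}}
\def\Co{\mathbb{C}}
\def\g{\mathfrak{g}}
\def\h{\mathfrak{h}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\fk{\mathfrak{k}}
\def\fl{\mathfrak{l}}
\def\fn{\mathfrak{n}}
\def\fr{\mathfrak{r}}
\def\fs{\mathfrak{s}}
\def\ft{\mathfrak{t}}
\def\fu{\mathfrak{u}}
\def\so{\mathfrak{so}}
\def\fsl{\mathfrak{sl}}
\def\gl{\mathfrak{gl}}
\def\su{\mathfrak{su}}
\def\R{\mathcal{R}}
\def\cP{\mathcal{P}}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\spa}{span}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Holonomy classification of pseudo-Riemannian manifolds of index two}
\author{Claude}
\date{Autonomous unpublished manuscript}

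\begin{document}

\begin{abstract}
Holonomy algebras of pseudo-Riemannian manifolds of signature
$(2,N)$ are classified for all $N$, with no additional structure
assumed. Every Berger subalgebra of $\so(2,N)$ is shown to be the
holonomy algebra of a real-analytic metric. This fails in index
three, and in index four it fails even for smooth metrics. The
K\"ahler case of the result corrects the known classification for
Lorentz-K\"ahler manifolds.
\end{abstract}

\maketitle

{\bf 2020 Mathematics Subject Classification:} 53C29, 53C50, 53C55

\tableofcontents

\section{Introduction}

A basic problem of pseudo-Riemannian geometry is to decide which
linear Lie algebras are holonomy algebras. Irreducible ones are
described by Berger's list \cite{Ber,Bry}, and this settles the
Riemannian case. For an indefinite metric one also has to treat
algebras that preserve an isotropic subspace but no non-degenerate
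one. In Lorentzian signature this was done by B\'erard-Bergery and
Ikemakhen \cite{BI93}, Leistner \cite{Lei} and Galaev \cite{Gmet}.

In the next signature, $(2,N)$, only special cases have been
available. They include the signature $(2,2)$ \cite{BI97,GT},
irreducible subalgebras \cite{DL}, Einstein manifolds of non-zero
scalar curvature \cite{GEin}, and the partial results of
\cite{Ike,ACL}. Galaev \cite{GLK} studied Lorentz-K\"ahler
manifolds, that is, holonomy algebras contained in
$\fu(1,n+1)\subset\so(2,2n+2)$. He had also observed \cite{Gnote} that
every subalgebra of $\so(n)$ is the orthogonal part of a holonomy
algebra in $\so(2,n+2)$, which is far from true in Lorentzian
signature.

Here we drop the K\"ahler hypothesis and classify all holonomy
algebras of index two. The result is stated in Section
\ref{secMain}. Apart from three algebras in dimension four, the
weakly irreducible not irreducible holonomy algebras form three
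families. Two of them are built from algebras of Lorentzian kind.
In the third family an isotropic plane is preserved, the
translations form a subspace $L\subset\Real^n\oplus\Real^n$, and the
main condition is that the orthogonal part lies in the span of the
bivectors $w_1\wedge w_2$, $(w_1,w_2)\in L$.

In Sections \ref{secPlane} and \ref{secLine} we find the Berger
algebras. We use the Bianchi identity from the start, so no list of
all weakly irreducible subalgebras is needed. In Section
\ref{secMetrics} we construct an analytic metric for each algebra.
The construction extends the idea of \cite{Gmet} of using weak
curvature tensors as the coefficients of a Walker metric. In the
same section we give Berger algebras of index three and four that
cannot be realized by analytic, respectively smooth, metrics.

In Section \ref{secLK} we return to Lorentz-K\"ahler manifolds. It
turns out that the list in \cite[Th. 3.1]{GLK} is incomplete and that
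the non-existence statement \cite[Th. 6.1]{GLK} does not hold. We give
the complete list, and check one of the missing algebras
independently by means of a K\"ahler potential.

\section{Preliminaries}

Let $V$ be a pseudo-Euclidean space. We identify $\Lambda^2V$ with
$\so(V)$ by $(a\wedge b)x=\la b,x\ra a-\la a,x\ra b$. If $e\neq0$ is
isotropic, then $e\wedge V$ is the set of elements of $\so(V)$ that
map $e^\bot$ into $\Real e$. A subalgebra $\g\subset\so(V)$ is {\it
weakly irreducible} if $0$ and $V$ are its only non-degenerate
invariant subspaces.

Let $\R(\g)$ be the space of linear maps $R:\Lambda^2V\to\g$ satisfying
the first Bianchi identity. They have the pair symmetry $\la
R(x,y)z,w\ra=\la R(z,w)x,y\ra$, and they may be viewed as the tensors
$\sum\xi_i\cdot\eta_i\in S^2\g$ with $\sum\xi_i\wedge\eta_i=0$ in
$\Lambda^4V$. If their values span $\g$, then $\g$ is a {\it Berger
algebra}. Holonomy algebras are Berger algebras by the Ambrose-Singer
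theorem.

\begin{lem}\label{LemF} If $F\subset V$ is $\g$-invariant and $R\in\R(\g)$, then
$$R(F,F^\bot)=0,\qquad R(F^\bot,F^\bot)F=0,\qquad R(F,V)F^\bot\subset F\cap F^\bot.$$
\end{lem}

{\it Proof.} The first equality follows from the pair symmetry, and
the second from the first and the Bianchi identity. The second gives
$\la R(F,V)F^\bot,F^\bot\ra=0$. \qed

\smallskip

In particular, a Berger algebra is a direct sum of weakly irreducible
Berger algebras acting on mutually orthogonal subspaces.

For a pseudo-Euclidean space $W$ and $\h\subset\so(W)$, let $\cP(\h)$
be the space of linear maps $P:W\to\h$ with
\begin{equation}\label{cyc}\la P(x)y,z\ra+\la P(y)z,x\ra+\la P(z)x,y\ra=0.\end{equation}
If their values span $\h$, then $\h$ is a {\it weak Berger algebra}.
Berger algebras are weak Berger algebras. If $\g$ preserves an
isotropic subspace $E$ and induces the algebra $\h$ on $E^\bot/E$, then
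for $R\in\R(\g)$ and $v\in V$ the map $x\mapsto R(x,v)$, $x\in E^\bot$,
induces an element of $\cP(\h)$.

\begin{lem}\label{LemP} If $\h$ preserves an orthogonal decomposition
$W=W'\oplus W''$, then $P(W')W''=0$ for all $P\in\cP(\h)$. If $\h$ is a
weak Berger algebra, it is therefore the direct sum of the weak Berger
algebras $\h\cap\so(W')$ and $\h\cap\so(W'')$.
\end{lem}

{\it Proof.} Take $x\in W'$ and $y,z\in W''$ in \eqref{cyc}. \qed

\smallskip

We will use the following known facts.
\begin{itemize}
\item[(F1)] If $W$ is Euclidean, the weak Berger subalgebras of $\so(W)$
are exactly the Riemannian holonomy algebras \cite{Lei}.
\item[(F2)] No proper subalgebra of $\so(1,m)$ is irreducible \cite{DO}.
\item[(F3)] $H^1(\fk,M)=0$ if $\fk$ is reductive and $M$ is a non-trivial
irreducible finite-dimensional module \cite{HS}.
\item[(F4)] The algebraic hull $\tilde\g$ of a linear Lie algebra $\g$
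satisfies $[\tilde\g,\tilde\g]=[\g,\g]$. It is the sum of a completely
reducible algebraic subalgebra and an ideal of nilpotent
endomorphisms \cite{Che,Mos}.
\item[(F5)] A real algebraic Lie algebra contains the hyperbolic part of
each of its elements $\eta$, i.e., the diagonalizable summand in the
real Jordan decomposition whose eigenvalues are the real parts of those
of $\eta$. By (F4), the hyperbolic part of $\eta\in\g$ normalizes $\g$.
\end{itemize}

From now on $V=\Real^{2,n+2}$, $n\geq0$, unless stated otherwise. Let
$E\subset V$ be an isotropic plane. A {\it splitting} is a
decomposition $V=E\oplus W\oplus E^*$, where $E^*$ is an isotropic
plane and $W=(E\oplus E^*)^\bot$ is Euclidean. Let $p_1,p_2\in E$ and
$q_1,q_2\in E^*$ be dual bases, and put $c=p_1\wedge p_2$. The
stabilizer of $E$ is
$$\so(V)_E=(\gl(E)\oplus\so(W))\ltimes(E\wedge W\oplus\Real c).$$
We identify $E\wedge W$ with $E\otimes W$. The components of an element
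$\xi$ in $\gl(E)$, $\so(W)$ and $E\otimes W$ are denoted by $B(\xi)$,
$A(\xi)$ and $Z(\xi)$. For $Z=p_1\wedge w_1+p_2\wedge w_2$ and
$Z'=p_1\wedge w'_1+p_2\wedge w'_2$ we have
\begin{equation}\label{br}[Z,Z']=(\la w_2,w_1'\ra-\la w_1,w_2'\ra)\,c.\end{equation}
For a subspace $L\subset E\otimes W$ put
$$Q(L)=\spa\{w_1\wedge w_2\mid p_1\wedge w_1+p_2\wedge w_2\in L\}\subset\so(W).$$
This space does not depend on the basis of $E$.

For a subalgebra $\g\subset\so(V)_E$ let $\fk$, $\fb$, $\h$ be its
projections to $\gl(E)\oplus\so(W)$, $\gl(E)$, $\so(W)$, and let
$$\fn=\g\cap(E\wedge W\oplus\Real c),\qquad L=Z(\fn).$$
The subalgebras containing $c$ are exactly the algebras
$$\g(\fk,L,\varphi)=\{B+A+Z+tc\mid B+A\in\fk,\ Z\in\varphi(B+A),\ t\in\Real\},$$
where $\fk\subset\gl(E)\oplus\so(W)$ is any subalgebra, $L\subset
E\otimes W$ is any $\fk$-invariant subspace, and $\varphi:\fk\to(E\otimes
W)/L$ is any 1-cocycle. Cocycles are used in a similar way in
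\cite{ACL}.

\section{The Classification Theorem}\label{secMain}

\begin{theorem}\label{ThMain}
For a weakly irreducible not irreducible subalgebra
$\g\subset\so(2,n+2)$ the following conditions are equivalent:
\begin{itemize}
\item[(a)] $\g$ is the holonomy algebra of a real-analytic metric on a ball;
\item[(b)] $\g$ is the holonomy algebra of a pseudo-Riemannian manifold;
\item[(c)] $\g$ is a Berger algebra;
\item[(d)] $\g$ is of one of the following types.
\end{itemize}

{\bf Type 0.} $n=0$, and $\g$ is one of the subalgebras $\gl(2,\Real)$,
$\fsl(2,\Real)$, $\gl(1,\Co)$ of $\gl(E)$, acting on $E\oplus E^*$.

{\bf Type I.} $\g$ is one of the algebras
$$(\Real\, p\wedge q\oplus\fs)\ltimes p\wedge U,\quad
\{A+\zeta(A)\,p\wedge q\mid A\in\fs\}\ltimes p\wedge U,\quad
\{A+p\wedge\psi(A)\mid A\in\fs\}\ltimes p\wedge U.$$
Here $p,q$ are isotropic, $\la p,q\ra=1$, and $V_1\subset U\subset
V'=\{p,q\}^\bot$ are subspaces with $V_1$ non-degenerate. The algebra
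$\fs\subset\so(V_1)$ is either $\h$ or $\so(1,m)\oplus\h$, where $m\geq2$
and $\h$ is a Riemannian holonomy algebra. The linear maps
$\zeta:\fs\to\Real$ and $\psi:\fs\to V'\cap V_1^\bot$ vanish on $[\fs,\fs]$.

{\bf Type II.} For a splitting $V=E\oplus W\oplus E^*$,
$$\g=\bigoplus_{j=1}^k\big(\{A+e_j\wedge\psi_j(A)\mid A\in\h_j\}\ltimes e_j\wedge U_j\big).$$
Here $W=W_1\oplus\dots\oplus W_k$ is an orthogonal decomposition, the
non-zero vectors $e_j\in E$ are pairwise non-proportional, $U_j\subset
W_j$, and $\h_j\subset\so(U_j)$ are Riemannian holonomy algebras. The
linear maps $\psi_j:\h_j\to(W_j\cap U_j^\bot)\oplus E$ vanish on
$[\h_j,\h_j]$.

{\bf Type III.} $\g=\g(\fk,L,\varphi)$, and there are an orthogonal
decomposition $W=W'\oplus W_1\oplus\dots\oplus W_k$, $k\geq0$, and
non-zero vectors $e_1,\dots,e_k\in E$ such that:
\begin{itemize}
\item $L=L'\oplus\bigoplus_ie_i\otimes W_i$ with $L'\subset E\otimes W'$, and
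$\varphi$ takes values in $(E\otimes W')/L'$;
\item $\h=\h'\oplus\h_1\oplus\dots\oplus\h_k$, where $\h'\subset Q(L')$ and the
$\h_i\subset\so(W_i)$ are non-zero irreducible Riemannian holonomy algebras;
\item for each $A\in\h_i$ there is $y\in V$ with $A+e_i\wedge y\in\g$.
\end{itemize}

Moreover, every algebra of these types satisfies {\rm(a)}, whether or
not it is weakly irreducible.
\end{theorem}

For $k=0$, type III consists of all subalgebras of $\so(V)_E$ with
$c\in\g$ and $\h\subset Q(L)$.

\begin{theorem}\label{ThBerger} For $r\leq2$, every Berger subalgebra of
$\so(r,s)$ is the holonomy algebra of a real-analytic metric. There is a
Berger subalgebra of $\so(3,9)$ that is not the holonomy algebra of any
real-analytic metric, and a Berger subalgebra of $\so(4,12)$ that is not
the holonomy algebra of any smooth metric.
\end{theorem}

Theorem \ref{ThBerger} is proved in Sections \ref{secRest} and
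\ref{secNon}. We do not know whether all Berger algebras of index three
can be realized by smooth metrics.

\medskip

{\bf Proof of Theorem \ref{ThMain}.} The implications
(a)$\Rightarrow$(b)$\Rightarrow$(c) are clear, and (d)$\Rightarrow$(a) is
proved in Section \ref{secMetrics}. Assume (c). The algebra $\g$ preserves
a degenerate subspace, hence its radical, which is an isotropic line or
plane. If $\Lambda^2E\subset\g$ for some invariant isotropic plane $E$, then
$\g$ is of type III by Proposition \ref{PropPlane}.

Suppose that there is no such plane. If $\g$ preserves an isotropic line,
then by Propositions \ref{PropI} and \ref{PropAnn} it is of type I or it
annihilates an isotropic plane. In the latter case it is of type II by
Proposition \ref{PropPlane}. If $\g$ preserves no isotropic line, then it
acts irreducibly on an isotropic plane, and it is of type 0 by Proposition
\ref{PropPlane}. \qed

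\medskip

{\bf Remark.} The types overlap, and we do not reduce their linear data to
normal forms. Continuous parameters cannot be avoided: already for $\fk=0$,
every subspace $L\subset\Real^2\otimes\Real^n$ gives a holonomy algebra
$L\oplus\Real c$. If $L=E\otimes W$, then $Q(L)=\so(W)$ and $\fk$ is
arbitrary, which contains the observation of \cite{Gnote} mentioned above.
Type I is the direct analogue of the Lorentzian list of \cite{BI93}.

\section{Berger algebras preserving an isotropic plane}\label{secPlane}

In this section $\g\subset\so(V)_E$ is a weakly irreducible Berger algebra.

\begin{prop}\label{PropPlane}
If $c\in\g$, then $\g$ is of type III. If $c\notin\g$ and $\fb$ is
irreducible, then $\g$ is of type 0. If $c\notin\g$ and $\fb=0$, then $\g$ is
of type II.
\end{prop}

Recall that an irreducible subalgebra $\fb\subset\gl(E)$ either contains
$\fsl(E)$ or lies in $\gl(1,\Co)=\Real\id\oplus\Real J$ for a complex structure
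$J$ on $E$. Put $\fa=\fk$ if $\fb$ is irreducible, and $\fa=\h$ otherwise. A
splitting embeds $\fa$ into $\so(V)$ as a completely reducible subalgebra. We
denote spaces of $\fa$-invariants by the superscript $\fa$.

\begin{lem}\label{LemSplit} There is a splitting such that $\fn$ is
$\fa$-invariant and $\g=[\fa,\fa]+\g^\fa+\fn$. In particular,
\begin{equation}\label{Zg}Z(\g)\subset L+(E\otimes W)^\fa.\end{equation}
\end{lem}

{\it Proof.} Let $\fr$ be the completely reducible subalgebra of $\tilde\g$
from (F4). It preserves a complement $W$ to $E$ in $E^\bot$, and a complement
to $E$ in $W^\bot$. The standard correction makes the latter isotropic and
keeps it invariant. For this splitting $\fr\subset\gl(E)\oplus\so(W)$.

The nilpotent ideal from (F4) acts trivially on $E^\bot/E$, and also on $E$
if $\fb$ is irreducible. So in the irreducible case $\fk\subset\fr$. In the
reducible case, each $A\in\h$ comes from some $B+A\in\fr$. Here $B$ is
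diagonalizable over $\Real$, since $\fr$ is completely reducible and preserves
a line in $E$. Thus $B$ is the hyperbolic part of $B+A$, and $A\in\fr$ by (F5).

In both cases $\fa\subset\tilde\g$, so $[\fa,\g]\subset\g$ and
$[\fa,\fa]\subset\g$. Let $\g_1\subset\g$ be the preimage of the center of
$\fa$ under the projection $\g\to\fa$. Then $\g=[\fa,\fa]+\g_1$ and
$[\fa,\g_1]\subset\fn$. Complete reducibility gives $\g_1=\g_1^\fa+\fn$. \qed

\smallskip

We fix this splitting. Let $\h_0$ be the span of all $A(R(x,v))$ with
$R\in\R(\g)$, $x\in E^\bot$, $v\in V$. It is a weak Berger algebra, and it is
an ideal of $\h$ because $\R(\g)$ is a $\g$-module. By Lemma \ref{LemP} and
(F1),
$$W=W_0\oplus W_1\oplus\dots\oplus W_k,\qquad\h_0=\h_1\oplus\dots\oplus\h_k,$$
where the $\h_i\subset\so(W_i)$ are non-zero irreducible Riemannian holonomy
algebras. Moreover, $A(R(W_0,V))=0$, and the spaces $A(R(W_i,V))$ span $\h_i$.
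The subspaces $W_0,\dots,W_k$ are $\h$-invariant. The algebra $\h$ is spanned
by $\h_0$ and the elements
$$A_R=A(R(q_1,q_2)),\qquad R\in\R(\g).$$

We need two components of $R$. The first is the symmetric form
$$T(q\otimes X,q'\otimes Y)=\la R(X,q)Y,q'\ra$$
on $E^*\otimes W$. We view it as an element of $S^2(E\otimes W)$. Its
contraction with $q\otimes X$ is $Z(R(X,q))$, so $T\in S^2Z(\g)$. The Bianchi
identity gives
\begin{equation}\label{AT}\la A_RX,Y\ra=T(q_1\otimes X,q_2\otimes Y)-T(q_2\otimes X,q_1\otimes Y).\end{equation}
Hence, if $T=\sum\varepsilon_\alpha Z_\alpha\otimes Z_\alpha$ with
$Z_\alpha=p_1\wedge w_1^\alpha+p_2\wedge w^\alpha_2$, then
\begin{equation}\label{AQ}A_R=-\sum\varepsilon_\alpha\, w_1^\alpha\wedge w_2^\alpha.\end{equation}

Next, for $x\in E^\bot$ and $q,q'\in E^*$, let $N(x)(q,q')$ be the
$E^*$-component of $R(x,q)q'$. It is the image of $q'$ under $B(R(x,q))$, and
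it is symmetric in $q,q'$ by the Bianchi identity. If $\fb$ is spanned by one
invertible endomorphism, this symmetry forces $N=0$. Since
$B(R(E^\bot,E^\bot))=0$ by Lemma \ref{LemF}, we obtain
\begin{equation}\label{b1}B(R(E^\bot,V))=0\quad\text{if $\fb$ is irreducible and }\dim\fb=1.\end{equation}

\begin{lem}\label{LemBlock} For each $i\geq1$ one of the following holds:
\begin{itemize}
\item[$(\alpha)$] $c\in\g$ and $\h_i\subset Q(L)$;
\item[$(\beta)$] there is $0\neq e_i\in E$ such that $e_i\wedge W_i\subset\g$ and
$F_i=\Real e_i\oplus W_i$ is $\g$-invariant.
\end{itemize}
\end{lem}

{\it Proof.} We first show that $(\alpha)$ holds if $L$ contains a non-zero
$\h_i$-submodule $M\subset E\otimes W_i$ that is not of the form $e\otimes
W_i$. This is clear if $M=E\otimes W_i$. Otherwise, for a suitable basis of
$E$,
$$M=\{p_1\wedge x+p_2\wedge\mu x\mid x\in W_i\},$$
where $\mu$ commutes with $\h_i$. By Schur's lemma $\mu=a+bI$ for an orthogonal
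complex structure $I$ commuting with $\h_i$, and $b\neq0$ by assumption. Then
$Q(M)=\spa\{x\wedge Ix\}=\fu(W_i,I)\supset\h_i$, and $c\in\g$ by \eqref{br}.

Suppose that $\h_i\subset\fa$. Then $\fn$ is an $\h_i$-module, and by
\eqref{Zg} the projection of $Z(\g)$ to $E\otimes W_i$ is $L_i=\fn\cap(E\otimes
W_i)$. If $L_i=0$, then $W_i$ is $\g$-invariant, which is impossible. If
$L_i=e_i\otimes W_i$, then $\fb$ preserves $\Real e_i$, because $L_i$ is
$\fk$-invariant, and we get $(\beta)$. In all other cases we get $(\alpha)$.

Suppose now that $\h_i\not\subset\fa$. Then $\fb$ is irreducible, and
$N(X)\neq0$ for some $R$ and some $X\in W_i$. By \eqref{b1}, $\fb\supset\fsl(E)$
or $\fb=\gl(1,\Co)$.

In the first case $\fk$ contains $\fsl(E)$, since a non-compact simple ideal of
$\fk$ projects trivially to $\so(W)$. Hence $Z(\g)=L=E\otimes W''$ for an
$\h$-invariant subspace $W''$. Its orthogonal complement in $W$ is
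$\g$-invariant. So $W''=W$, and $(\alpha)$ holds.

In the second case $(E\otimes W)^\fa=0$, so again $Z(\g)=L$. The map $N(X)$ is
symmetric and complex linear in its second argument, hence complex bilinear. For
$p\in E$ the pair symmetry gives
$$\la R(p,q')X,q\ra=-\la p,N(X)(q,q')\ra.$$
Therefore the elements $Z(R(p,q'))$ span a $J$-invariant subspace of $L$ with a
non-zero projection to $E\otimes W_i$. The space $L\cap JL$ is invariant under
$\fk$ and $\fb$, hence under $\h$. Its intersection with $E\otimes W_i$ is thus a
non-zero $J$-invariant $\h_i$-module, and $(\alpha)$ holds. \qed

\begin{lem}\label{LemA} $A_R\in Q(L)$ for all $R\in\R(\g)$.\end{lem}

{\it Proof.} Let $\fb$ be reducible, and let $\pi$ be the orthogonal projection
of $W$ onto $\h W$. Since $L$ is $\h$-invariant, \eqref{Zg} gives
$(\id\otimes\pi)Z(\g)\subset L$. As $A_R=\pi A_R\pi$, we may replace each
$w^\alpha_a$ in \eqref{AQ} by $\pi w_a^\alpha$. This proves the claim.

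If $\fb$ is irreducible and not of the form $\Real J$, then $(E\otimes W)^\fa=0$.
So $Z(\g)=L$, and \eqref{AQ} applies directly.

Let $\fb=\Real J$. Then $\h_0\subset\fa$ by \eqref{b1}, and $L$ is the sum of its
intersections with the spaces $E\otimes W_j$, $j\geq0$. Let $T_j\in S^2(E\otimes
W_j)$ be the diagonal blocks of $T$. Since $A_R$ preserves each $W_j$, it is
enough to show that $T_j\in S^2L$. For $j\geq1$ this follows from \eqref{Zg}. For
$j=0$ it holds because $R(W_0,V)\subset\fn$ by \eqref{b1}. \qed

\subsection{Proof of Proposition \ref{PropPlane}}

Suppose that $i$ satisfies $(\beta)$. Then $F_i\cap F_i^\bot=\Real e_i$ and
$F_i+F_i^\bot=e_i^\bot$. We may choose the basis of $E^*$ with $q_2\in F_i^\bot$.
Lemma \ref{LemF}, applied to $F_i$ and to $F_i^\bot$, gives
\begin{equation}\label{lift}R(W_i,V)\subset\h_i+e_i\wedge V,\qquad A_RW_i=0.\end{equation}
Also, the projection of $Z(\g)$ to $E\otimes W_i$ equals $e_i\otimes W_i$.

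{\bf Suppose that $c\in\g$.} Let $W'$ be the orthogonal complement to the sum of
those $W_i$ that satisfy $(\beta)$. Let $\h'$ be spanned by the $A_R$ and by the
remaining $\h_i$. By \eqref{lift} and Lemmas \ref{LemBlock} and \ref{LemA},
$\h'\subset\so(W')\cap Q(L)$. Projecting to $W'$ we get $\h'\subset Q(L')$, where
$L'=L\cap(E\otimes W')$. The other conditions of type III follow from the previous
paragraph.

In the rest of the proof $c\notin\g$, so all $i$ satisfy $(\beta)$. Let $X,Y\in
W_0$. The components $B$ and $A$ of $R(X,Y)$ vanish. So does the component $Z$,
since $\la R(X,Y)X',q\ra=\la R(X',q)X,Y\ra=0$ for $X'\in W$. Thus
$R(X,Y)\in\g\cap\Real c=0$, and $A_RW_0=0$ by the pair symmetry. With \eqref{lift}
this gives
$$A_R=0,\qquad\h=\h_0.$$

{\bf Suppose that $\fb$ is irreducible.} Then $(\beta)$ is impossible, so $\h=0$
and $\fa=\fb$. The associative algebra generated by $\fb$ contains a complex
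structure $J$, which preserves $L$. By \eqref{br}, $[Z,JZ]\neq0$ for $Z\neq0$. Hence
$L=0$ and $\fn=0$. By \eqref{Zg}, $Z(\g)=0$, so $W$ is invariant and therefore zero.
If $\dim\fb=1$, then $R(E^\bot,V)=0$ by \eqref{b1}. This implies
$R(q_1,q_2)\in\g\cap\Real c=0$, so $\R(\g)=0$, a contradiction. Thus $\fb$ is
$\fsl(E)$, $\gl(E)$ or $\gl(1,\Co)$, and Lemma \ref{LemSplit} gives $\g=\fb$.

{\bf Suppose that $\fb=0$.} Put $V_0=E\oplus W_0\oplus E^*$ and
$\fn_0=\fn\cap\so(V_0)$, so that $\fn=\fn_0\oplus\bigoplus_ie_i\wedge W_i$. We have
$R(V_0,V_0)\subset\fn$. Hence the restriction $R^0$ of the 4-tensor $R$ to $V_0$
belongs to $S^2\fn_0$. The map $Z$ is injective on $\fn_0$, and it takes $R^0$ to a
constant multiple of the block $T_0$ of $T$.

Define operators on $W_0$ by $\la T_{ab}X,Y\ra=T(q_a\otimes X,q_b\otimes Y)$. By
\eqref{AT} they are symmetric and $T_{12}=T_{21}$. Since $c\notin\g$, the bracket
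\eqref{br} vanishes on the elements $p_1\wedge T_{a1}X+p_2\wedge T_{a2}X$ of $L$.
This means that
$$[T_{11},T_{12}]=[T_{12},T_{22}]=0,\qquad T_{11}T_{22}=T_{22}T_{11}=T_{12}^2.$$
In a common orthonormal eigenbasis $x_l$ we therefore have $T_0=\sum\pm(u_l\otimes
x_l)^2$ with $u_l\in E$. So the values of $R^0$ are spanned by elements of $\g$ of
the form $u\wedge y$, $u\in E$, $y\in E^\bot$.

For a line $\ell=\Real e\subset E$, let $\h_\ell$ be the sum of the $\h_i$ with
$e_i\in\ell$, and put $\g_\ell=\g\cap(\h_\ell+e\wedge E^\bot)$. By \eqref{lift} and
the last paragraph, the $\g_\ell$ span $\g$. Write $Z(\g_\ell)=e\otimes W_\ell$. Then
$W_\ell$ is the sum of $W_\ell\cap W_0$ and of the $W_i$ with $e_i\in\ell$. Let
$\xi\in\g_\ell$ and $\xi'\in\g_{\ell'}$, where $\ell\neq\ell'$, $Z(\xi)=e\otimes x$,
$Z(\xi')=e'\otimes x'$ and $x,x'\in W_0$. Then $[\xi,\xi']=\la x,x'\ra e'\wedge e$, so
$x\perp x'$. Thus the $W_\ell$ are mutually orthogonal. They span $W$, since $\g$
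annihilates their common orthogonal complement in $W$. If $W_\ell=0$, then
$\g_\ell=0$.

Fix $e'\in E\setminus\ell$. The space $\g_\ell\cap\fn$ consists of the elements
$e\wedge(x+\chi(x)e')$, where $x$ runs over a subspace $U_\ell\subset W_\ell$ and
$\chi$ is a linear form on $W_\ell$ vanishing on the $W_i\subset W_\ell$. Replace each
$W_\ell$ by $\{x+\chi(x)e'\mid x\in W_\ell\}$ and adjust $E^*$. In the new splitting
$$\g_\ell=\{A+e\wedge\psi(A)\mid A\in\h_\ell\}\ltimes e\wedge U_\ell$$
for a unique linear map $\psi:\h_\ell\to(W_\ell\cap U_\ell^\bot)\oplus\Real e'$. The
bracket of $A+e\wedge\psi(A)$ and $A'+e\wedge\psi(A')$ is $[A,A']$, so $\psi$ vanishes
on $[\h_\ell,\h_\ell]$. Hence $\g$ is of type II. \qed

\section{Berger algebras preserving an isotropic line}\label{secLine}

Let $\g$ be a weakly irreducible Berger algebra preserving an isotropic line $\Real
p$, and write $\xi p=\lambda(\xi)p$. Choose an isotropic $q$ with $\la p,q\ra=1$, and
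identify the Lorentzian space $V'=p^\bot/\Real p$ with $\{p,q\}^\bot$. The algebra
$\fs\subset\so(V')$ induced by $\g$ is a weak Berger algebra, since the spaces
$R(p^\bot,V)$ span $\g$. The subspace
$$U=\{u\in V'\mid p\wedge u\in\g\}$$
is $\fs$-invariant.

\begin{prop}\label{PropI} If $\fs$ preserves no isotropic line, or annihilates a
time-like vector, then $\g$ is of type I.
\end{prop}

{\it Proof.} In both cases $V'$ is an orthogonal sum $M_0\oplus M_1\oplus\dots\oplus
M_k$, where $M_0$ is a trivial module and the other $M_i$ are non-trivial and
irreducible. Put $V_1=M_1\oplus\dots\oplus M_k$. By Lemma \ref{LemP}, $\fs$ is the sum
of its intersections with the $\so(M_i)$. By (F1) and (F2) it has the required form.

If $M_i\not\subset U$ for some $i\geq1$, then $M_i\perp U$. The $p\wedge M_i$-components
of the elements of $\g$ then define a cocycle of the reductive algebra $\g/(p\wedge
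U)\subset\Real\oplus\fs$. By (F3) it vanishes after a change of $q$, so $M_i$ becomes
$\g$-invariant. This is impossible, and therefore $V_1\subset U$.

Thus $\g=\g'+p\wedge V_1$, where $\g'=\g\cap(\fs\oplus p\wedge V_1^\bot)$. The algebra
$p\wedge V_1^\bot$ is solvable and commutes with $\fs$, so $[\fs,\fs]\subset\g'$. If
$\lambda=0$, we get the third algebra of type I. Otherwise we can choose $q\in V_1^\bot$
so that $\g'$ contains $\xi=A+p\wedge q$ with $A$ central in $\fs$. On $\fs\oplus
p\wedge V_1^\bot$ the map ${\rm ad}\,\xi$ is the projection onto $p\wedge M_0$. Hence $\g$
is the sum of $p\wedge U$ and a subalgebra of $\Real\, p\wedge q\oplus\fs$ that projects
onto $\fs$. This gives the first two algebras. \qed

\smallskip

In the remaining case $\g$ preserves an isotropic plane $E=\spa\{p,p'\}$.

\begin{prop}\label{PropAnn} Suppose that $\g$ preserves $E$, that $\fs$ annihilates no
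time-like vector, and that $\Lambda^2E'\not\subset\g$ for all invariant isotropic planes
$E'$. Then $\g E=0$.
\end{prop}

{\it Proof.} The space $U$ is non-degenerate, since otherwise its radical and $p$ would
span an excluded plane $E'$. Also $p'\notin U$. One of the spaces $U$, $U^\bot\subset V'$
is Euclidean. If both components of $p'$ in $U\oplus U^\bot$ were non-zero, then $\fs$
would annihilate the Euclidean one, hence also the other one, which is time-like. So
$p'\in U^\bot$, the space $U^\bot$ is Lorentzian, and $U$ is Euclidean. By Lemma
\ref{LemF} for $F=\Real p\oplus U$,
\begin{equation}\label{RU}R(u,q)\,(\Real p\oplus U^\bot)\subset\Real p\quad\text{for all }u\in U.\end{equation}

{\it Step 1: $\g p=0$.} We have $\lambda(R(v,v'))=\la R(p,q)v,v'\ra$. Suppose that
$\lambda\neq0$. Then $R(p,q)\neq0$ for some $R$, and $R(p,q)=p\wedge y$ by Lemma
\ref{LemF}. If $\la y,p\ra\neq0$, put $\eta=p\wedge y$. Otherwise we may take $y\in U$,
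and we put $\eta=R(y,q)$, so that $\lambda(\eta)=\la y,y\ra$. In both cases
$\lambda(\eta)\neq0$, and $\eta$ induces on $V'$ an element of $\so(U)$. So the hyperbolic
part of $\eta$ is $\lambda(\eta)\,p\wedge q$ for a new choice of $q$. By (F5), $\g$ is the
sum of $p\wedge U$ and a subalgebra of $\Real\,p\wedge q\oplus\fs$. Hence $\g$ preserves
the non-degenerate subspace $U^\bot\subset\{p,q\}^\bot$, a contradiction.

{\it Step 2: $\g p'\subset\Real p$.} Otherwise some $\eta\in\g$ acts on $E/\Real p$ as the
identity. For a suitable choice of $p'\in E$, its hyperbolic part is $p'\wedge q'$, where
$q'$ is isotropic, $\la p',q'\ra=1$ and $\la p,q'\ra=0$. By (F5) we get a grading
$\g=\g_{-1}\oplus\g_0\oplus\g_1$. Since $E$ is invariant, $\g_{-1}\subset\Real\,p\wedge q'$.
Since $U\perp p'$, it follows that $\g_{-1}=0$. Next, $\g_1=p'\wedge U_1$, where
$U_1\subset\{p,p',q'\}^\bot$ and $p\notin U_1$. So $U_1$ is Euclidean, and
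$\spa\{p',q'\}\oplus U_1$ is a proper non-degenerate invariant subspace, a contradiction.

{\it Step 3: $\g p'=0$.} By Step 2 and the pair symmetry, $R(p',p^\bot)=0$. Hence
$R(p^\bot,p^\bot)p'=0$, and so $R(p',q)\in p\wedge V$. By Step 1, $R(p',q)=p\wedge u$ with
$u\in U$. Suppose that $\g p'\neq0$. Then $u\neq0$ for some $R$, and $\eta=R(u,q)$ satisfies
$\eta p'=\la u,u\ra p\neq0$. By \eqref{RU}, $\eta v=\la y,v\ra p$ for all $v\in U^\bot$, where
$y\in U^\bot$ and $\la y,p'\ra\neq0$.

Let $\xi\in\g$ induce an element $A\in\fs\cap\so(U^\bot)$. Then $[\xi,\eta]$ acts trivially
on $V'$. So it lies in $p\wedge U$ and annihilates $U^\bot$. On the other hand,
$[\xi,\eta]v=\la Ay,v\ra p$ for $v\in U^\bot$. Thus $Ay=0$, and $\fs y=0$ by Lemma \ref{LemP}.
Now $\fs$ annihilates the Lorentzian plane $\spa\{y,p'\}\subset V'$, a contradiction. \qed

\section{Construction of the metrics}\label{secMetrics}

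Near $0\in V$ we will construct a $V$-valued coframe $\theta$ and a $\g$-valued 1-form $\omega$
such that
\begin{equation}\label{tors}d\theta+\omega\wedge\theta=0.\end{equation}
Then $\omega$ is the Levi-Civita connection of the metric $\la\theta,\theta\ra$, and the
holonomy algebra at $0$ is contained in $\g$. If $\omega$ restricts to zero on a line through
$0$, then the holonomy algebra contains all values of $\Omega=d\omega+\omega\wedge\omega$ at the
points of this line.

Let $x$ be the position vector in a non-degenerate subspace $V_1$. For $P\in\cP(\so(V_1))$
define a 1-form and a 2-form on $V_1$ by
$$a(P)=\tfrac23\la P(x)x,dx\ra,\qquad\sigma(P)(X,X')=2\la P(x)X,X'\ra.$$
The identity \eqref{cyc} gives $d\,a(P)=\sigma(P)$ for constant $P$.

\subsection{Types I and II}

Each algebra of type I, and each summand in type II, has the form
$$\fl=\{A+e\wedge y(A)\mid A\in\fs\}+e\wedge\tilde U.$$
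Here $e$ is isotropic, $V_1\subset e^\bot$ is non-degenerate, $\fs\subset\so(V_1)$ is a weak
Berger algebra, $y:\fs\to V_1^\bot$ is linear, $V_1\subset\tilde U\subset V$ and $e\notin\tilde
U$. Choose an isotropic $q\perp V_1$ with $\la e,q\ra=1$. Write the points of $V$ as $v=z+tq$
with $z\in e^\bot$, and let $x$ be the projection of $v$ to $V_1$. Take bases $P_l$ of $\cP(\fs)$
and $u_l$ of $\tilde U$, and put
$$P=\sum_l t^{2l}P_l,\qquad Y=y\circ P,\qquad Sz=\sum_l\la u_l,z\ra u_l.$$
Define $\theta=dv+\delta e$ and $\omega$ by
\begin{align*}
\delta&=a(P)+\big(\la Y(x),z\ra+\tfrac t2\la Sz,z\ra\big)dt,\\
\omega&=\big(P(x)+e\wedge(Y(x)+tSz+\gamma)\big)dt-e\wedge P(x)dx,
\end{align*}
where the $V_1$-valued function $\gamma$ is determined by
$$\la\gamma,dx\ra=\la Y(dx),z\ra-a(\partial_tP)-\la Y(x)+tSz,e\ra\, a(P).$$
The form $\omega$ takes values in $\fl$. In $\omega\wedge\theta$ the two terms $\pm dt\wedge
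P(x)dx$ cancel, and we get
\begin{align*}
d\theta&=\Big(\sigma(P)+dt\wedge\big(a(\partial_tP)-\la Y(dx),z\ra-\la Y(x)+tSz,dz\ra\big)\Big)e,\\
\omega\wedge\theta&=\Big(-\sigma(P)+dt\wedge\big(\la Y(x)+tSz,\,dz+a(P)e\ra+\la\gamma,dx\ra\big)\Big)e.
\end{align*}
So \eqref{tors} holds. Let $z'\in e^\bot$ have the projection $x'\in V_1$. On the line $z=0$ we
have $\omega=0$ and
$$\Omega(z',q)=P(x')+e\wedge\big(Y(x')+Y^*z'+tSz'\big),$$
where the adjoint map $Y^*$ takes values in $V_1$. The part that is odd in $t$ spans
$e\wedge\tilde U$, since $S(e^\bot)=\tilde U$. The even part spans $\fl$ modulo $e\wedge\tilde U$.
Hence the holonomy algebra is $\fl$. This settles type I.

Let $\g=\bigoplus\fl_j$ be of type II. Construct $\delta_j$ and $\omega_j$ for each summand, with
$q=q^{(j)}\in E^*$, and put
$$\theta=dv+\sum\delta_je_j,\qquad\omega=\sum\omega_j.$$
Since $\g E=0$, equation \eqref{tors} still holds. The summands commute, so
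$\Omega=\sum\Omega_j$. For $i\neq j$ the form $\omega_i$ does not involve the coordinates on $W_j$.
Hence $\Omega(z',\cdot)=\Omega_j(z',\cdot)$ for $z'\in W_j$. On the line $\Real q^{(j)}$ the form
$\omega_j$ vanishes, so parallel transport along this line centralizes $\fl_j$. The computation
above, with $z'\in W_j$, shows that the holonomy algebra contains $\fl_j$. Thus it equals $\g$.

\subsection{Type III}

Put $V^\flat=E\oplus W'\oplus E^*$ and $\g^\flat=\g\cap\so(V^\flat)$. There are linear maps
$y_i:\h_i\to V^\flat$ such that $\g$ is spanned by $\g^\flat$, the spaces $e_i\wedge W_i$ and the
elements $A+e_i\wedge y_i(A)$, $A\in\h_i$. Since $L$ is $\fk$-invariant, $\g$ preserves the lines
$\Real e_i$. We write $\xi e_i=\lambda_i(\xi)e_i$. Choose the bases and scale the $e_i$ so that $\la
e_i,q_1\ra=1$ for all $i$. The invariance of $\Real e_j$ then gives
\begin{equation}\label{eij}\la y_i(\h_i),e_j\ra=0\quad\text{unless }e_i=e_j.\end{equation}
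Write the points of $V$ as $tq_1+sq_2+z$ with $z\in E^\bot$, and let $x_i$ be the $W_i$-component
of $z$.

{\it The surface $z=0$.} Let $\xi_1,\xi_2,\dots$ be a basis of $\g^\flat$ and $\Xi(t)=\sum_l
t^l\xi_l$. The forms
$$\omega_0=\Xi(t)\,ds,\qquad\theta_0=\exp(-s\,\Xi(t))q_1\,dt+q_2\,ds$$
satisfy $d\theta_0+\omega_0\wedge\theta_0=0$. Put
$$\theta^a=\la p_a,\theta_0\ra,\qquad\nu=\theta^1\wedge\theta^2,\qquad\tau_i=\la e_i,\theta_0\ra.$$
The form $\nu$ does not vanish near the origin. Since $\h'\subset Q(L')$, there are elements
$Z_\alpha=p_1\wedge w_1^\alpha+p_2\wedge w_2^\alpha\in L'$ and analytic functions $\rho_\alpha(t,s)$
with
$$A(d\omega_0)=\sum\rho_\alpha\,(w_1^\alpha\wedge w_2^\alpha)\,\nu.$$
Below, $\equiv$ denotes equality modulo $E$-valued multiples of $\nu$.

{\it First extension.} Let $\ell^\alpha_a=\la w_a^\alpha,z\ra$. We omit the index $\alpha$, and sum
over it and over $a,b\in\{1,2\}$. Define
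\begin{align*}
\theta^\flat&=\theta_0+dz+\omega_0z-\tfrac12\sum\rho\,\ell_a\ell_b\,\theta^ap_b,\\
\omega^\flat&=\omega_0-\sum\rho\,\ell_a\theta^aZ+\tfrac12\sum\rho\,(\ell_1d\ell_2-\ell_2d\ell_1)\,c.
\end{align*}
The three summands of $\omega^\flat$ contribute to the torsion as follows:
\begin{align*}
d\theta^\flat+\omega_0\wedge\theta^\flat&\equiv\sum\rho\,(\ell_2w_1-\ell_1w_2)\,\nu-\tfrac12\sum\rho\,(\ell_ad\ell_b+\ell_bd\ell_a)\wedge\theta^ap_b,\\
-\sum\rho\,\ell_a\theta^a\wedge Z\theta^\flat&\equiv\sum\rho\,(\ell_1w_2-\ell_2w_1)\,\nu+\sum\rho\,\ell_ad\ell_b\wedge\theta^ap_b,\\
\tfrac12\sum\rho\,(\ell_1d\ell_2-\ell_2d\ell_1)\wedge c\,\theta^\flat&=-\tfrac12\sum\rho\,(\ell_ad\ell_b-\ell_bd\ell_a)\wedge\theta^ap_b.
\end{align*}
Hence $d\theta^\flat+\omega^\flat\wedge\theta^\flat\equiv0$.

{\it The summands $\h_i$.} Choose analytic $\cP(\h_i)$-valued functions $P_i(t,s)$ and $P'_i(t,s)$
with
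$$dP_i+\lambda_i(\omega_0)P_i=P_i'\,\tau_i.$$
For $P_i$ this is a linear ordinary differential equation along the curves $\tau_i=0$, which are
transversal to the $t$-axis. So we may prescribe $P_i(t,0)$ to be a polynomial whose coefficients
span $\cP(\h_i)$. Put $Y_i=y_i\circ P_i$ and
\begin{align*}
\delta_i&=a(P_i)+\la Y_i(x_i),z\ra\,\tau_i,\\
\omega_i&=\big(P_i(x_i)+e_i\wedge(Y_i(x_i)+\gamma_i)\big)\tau_i-e_i\wedge P_i(x_i)dx_i,
\end{align*}
where the $W_i$-valued function $\gamma_i$ is determined by
$$\la\gamma_i,dx_i\ra=\la Y_i(dx_i),z\ra-a(P_i')-\sum_j\la Y_j(x_j),e_i\ra\,a(P_i).$$
Let $\theta=\theta^\flat+\sum_i\delta_ie_i$ and $\tilde\omega=\omega^\flat+\sum_{i\geq1}\omega_i$. The
$W_i$-component of $\theta$ is $dx_i$, and $\la e_i,\theta\ra=\tau_i$. Therefore
\begin{align*}
d(\delta_ie_i)+\omega^\flat\wedge\delta_ie_i&\equiv\Big(\sigma(P_i)+\tau_i\wedge\big(a(P_i')-\la Y_i(dx_i),z\ra-\la Y_i(x_i),dz\ra\big)\Big)e_i,\\
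\omega_i\wedge\theta&\equiv\Big(-\sigma(P_i)+\tau_i\wedge\big(\la Y_i(x_i),dz\ra+\la\gamma_i,dx_i\ra+\sum_j\la Y_i(x_i),e_j\ra a(P_j)\big)\Big)e_i.
\end{align*}
After summation over $i$, the two double sums cancel by \eqref{eij}. So
$$d\theta+\tilde\omega\wedge\theta=(\kappa_1p_1+\kappa_2p_2)\,\nu$$
for some analytic functions $\kappa_1,\kappa_2$. Since $c\,\theta=\theta^2p_1-\theta^1p_2$, the
$\g$-valued form
$$\omega=\tilde\omega-(\kappa_1\theta^1+\kappa_2\theta^2)\,c$$
satisfies \eqref{tors}. At the origin $\theta$ is the identity map, so it is a coframe nearby.

{\it The holonomy.} On the surface $z=0$ the forms $\theta$ and $\tilde\omega$ restrict to $\theta_0$
and $\omega_0$. Hence $\kappa_1=\kappa_2=0$ there, and $\omega$ also restricts to $\omega_0$. In
particular it restricts to zero on the $t$-axis, where $\Omega(\partial_t,\partial_s)=\Xi'(t)$. So the
holonomy algebra contains $\g^\flat$, and with it $c$. For $X,X'\in W_i$ we have on the $t$-axis, modulo
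$\Real c$,
$$\Omega(X,\partial_t)=P_i(X)+e_i\wedge Y_i(X),\qquad\Omega(X,X')=-e_i\wedge\big(P_i(X)X'-P_i(X')X\big).$$
The first formula gives all the elements $A+e_i\wedge y_i(A)$. By \eqref{cyc}, a vector of $W_i$
orthogonal to all $P(X)X'-P(X')X$, $P\in\cP(\h_i)$, lies in the kernel of every $P$. This common kernel
is a proper $\h_i$-invariant subspace, so it is zero. Thus the second formula gives $e_i\wedge W_i$, and
the holonomy algebra is $\g$.

\subsection{Type 0 and the remaining Berger algebras}\label{secRest}

The algebras of type 0 are known to be holonomy algebras \cite{BI97,GT}. We recall analytic examples.
The algebras $\gl(2,\Real)$ and $\gl(1,\Co)$ are realized by the symmetric spaces ${\rm SL}(3,\Real)/{\rm
GL}(2,\Real)$ and ${\rm SL}(2,\Co)/\Co^*$. Calabi's metric \cite{Cal} with the potential $f(r)$, where
$$f'(r)=(1+r^{-m-1})^{1/(m+1)},\qquad r=|z_0|^2+\dots+|z_m|^2,$$
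has the holonomy algebra $\su(m+1)$. Replacing $|z_0|^2$ by $-|z_0|^2$ gives, in the domain $r>0$, an
analytic metric with the same complexification. Its holonomy algebra is therefore $\su(1,m)$, cf.
\cite[Sec. 2]{ACL}. For $m=1$ this is the algebra $\fsl(2,\Real)$ of type 0. The proof of Theorem
\ref{ThMain} is complete.

To prove the first statement of Theorem \ref{ThBerger}, we may assume that $\g$ is weakly irreducible.
The Riemannian and Lorentzian cases are known \cite{Ber,Bry,Lei,Gmet}. By Theorem \ref{ThMain}, only the
irreducible subalgebras of $\so(2,N)$ remain. By \cite[Th. 1]{DL} each of them is one of
$$\so(2,N),\quad\fu(1,m),\quad\su(1,m),\quad\fu(1)\oplus\so(1,m),\quad\so(1,2)\subset\so(2,3).$$
We have just realized $\su(1,m)$. The others are realized by symmetric spaces: real and complex space
forms, ${\rm SO}_0(3,m)/({\rm SO}(2)\times{\rm SO}_0(1,m))$, and ${\rm SL}(3,\Real)/{\rm SO}_0(1,2)$.

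\subsection{Non-existence result}\label{secNon}

We now prove the rest of Theorem \ref{ThBerger}. Let $r\in\{3,4\}$ and $V=E\oplus W\oplus E^*$. Here $E$ is
isotropic with a basis $p_1,\dots,p_r$, and $W$ is the orthogonal sum of Euclidean planes $W_1,\dots,W_r$.
The signature is $(r,3r)$. Define $a_j,b_j\in E$, $1\leq j\leq r$, by
\begin{align*}
r=3:&\quad a_j=p_1,\qquad b_1=p_2,\quad b_2=p_3,\quad b_3=-p_2-p_3;\\
r=4:&\quad a_j=\varepsilon_j(p_1+jp_3),\qquad b_j=p_2+jp_4,\qquad(\varepsilon_j)=(1,-3,3,-1).
\end{align*}
Put $E_j=\spa\{a_j,b_j\}$ and $c_j=a_j\wedge b_j$. Up to a factor, $\sum c_j=0$ is the only linear relation
between the $c_j$. The $b_j$ span a plane $\Pi$. Let $B\in\gl(E)$ be the projection onto $\Pi$ with $Ba_j=0$.
Let $J_j=x_j\wedge y_j$ span $\so(W_j)$, and put
$$\ft=\Big\{\sum t_jJ_j\ \Big|\ \sum t_j=0\Big\},\qquad\g=(\Real B\oplus\ft)\ltimes\Big(\sum E_j\wedge W_j+\Lambda^2E\Big).$$
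The space $\R(\g)$ contains the squares of all decomposable elements of $\g$, and also the tensors
$$(b_1\wedge b_2)\cdot B,\qquad\sum_j\big(c_j\cdot J_j+(a_j\wedge x_j)\cdot(b_j\wedge y_j)\big).$$
The last tensor lies in $S^2\g$ because $\sum c_j=0$. Its values project onto $\ft$ because there is no other
relation. So $\g$ is a Berger algebra.

Suppose that $\g$ is the holonomy algebra of a connected manifold, which we may take simply connected. Choose
local coframes $\theta$ from the holonomy bundle, and use them to regard vectors and bivectors of $V$ as
differential forms. Let $\beta$ and $\alpha_j$ be the $B$- and $J_j$-components of the connection form. Then
$d\beta$ and $d\alpha_j$ are the corresponding components of the curvature. These 2-forms are globally defined,
and by the Ambrose-Singer theorem none of them vanishes identically.

Equation \eqref{tors} gives $da_j=0$ and $db_j=\beta\wedge b_j$. Hence $dc_j=\beta\wedge c_j$ and $d\beta\wedge
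b_j=0$, so $d\beta$ takes values in $\Lambda^2\Pi$. The subspace $F_j=E_j\oplus W_j$ is invariant. By Lemma
\ref{LemF} for $F_j^\bot$, the form $d\alpha_j$ takes values in $\Lambda^2F_j$. Since $\sum d\alpha_j=0$, we get
$d\alpha_j=fc_j$ with one function $f$ for all $j$. Differentiation gives $(df+f\beta)\wedge c_j=0$. Thus
$df+f\beta$ takes values in $\bigcap E_j$.

If $r=4$, then $df+f\beta=0$. As $f$ is not identically zero, it vanishes nowhere. Therefore $d\beta=0$
everywhere, a contradiction.

If $r=3$, then $df+f\beta$ is a multiple of the closed form $p_1$. Where $f\neq0$, this gives $d\beta\wedge
p_1=0$, and hence $d\beta=0$. So $d\beta$ vanishes on a non-empty open set. For an analytic metric it vanishes
everywhere, a contradiction. Theorem \ref{ThBerger} is proved. \qed

\section{Lorentz-K\"ahler manifolds}\label{secLK}

We use the notation of \cite{GLK}. With respect to a Witt basis $p,e_1,\dots,e_n,q$ of $\Co^{1,n+1}$, the
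stabilizer of $\Co p$ in $\fu(1,n+1)$ consists of the matrices
$$(a,A,Z,t)=\begin{pmatrix}a&-\bar Z^T&it\\0&A&Z\\0&0&-\bar a\end{pmatrix},\qquad a\in\Co,\ A\in\fu(n),\ Z\in\Co^n,\ t\in\Real.$$
The pair $(a,A)$ acts on $Z$ as $\bar a+A$.

\begin{theorem}\label{ThLK} Let $n\geq1$. A weakly irreducible not irreducible subalgebra of $\fu(1,n+1)$ is the
holonomy algebra of a Lorentz-K\"ahler manifold exactly when it is conjugate to an algebra
$$\{(a,A,Z+\varphi(a,A),t)\mid(a,A)\in\fk,\ Z\in L,\ t\in\Real\}$$
with the following data:
\begin{itemize}
\item $\Co^n=\Co^m\oplus\Co^l\oplus\Co^{n-m-l}$ is an orthogonal decomposition, and $L=\Co^m\oplus L_0$, where
$L_0$ is a real form of $\Co^l$;
\item $\fk$ is a subalgebra of $\{(a,A_0+i(\im a)\Gamma)\mid a\in\Co,\ A_0\in\fu(m)\}$, where $\Gamma=\sum
f_j\bar f_j^T$ for a basis $f_j$ of $L_0$ that is orthonormal for the real scalar product;
\item $\varphi$ is a linear map from $\fk$ to the real orthogonal complement $L^\bot\subset\Co^n$ that vanishes
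on $[\fk,\fk]$, and $(\bar a+A)\varphi(\fk)=0$ for all $(a,A)\in\fk$.
\end{itemize}
\end{theorem}

{\bf Proof.} A bivector $e\wedge y$ with isotropic $e\neq0$ is complex linear only if $y\in\Co e$. Since $n\geq1$,
this excludes weakly irreducible algebras of types I and II. In type III it forces $k=0$ and, up to conjugation,
$E=\Co p$. So by Theorem \ref{ThMain} we have to find the algebras $\g(\fk,L,\varphi)\subset\fu(1,n+1)$ with
$$\h\subset Q(L)=\spa_\Real\{iZ\bar Z^T\mid Z\in L\}.$$
Write $L\cap iL=\Co^m$ and $L+iL=\Co^m\oplus\Co^l$. If $\bar a+A$ preserves $L$, then $A$ preserves these two
spaces. Such an $A$ lies in $Q(L)$ if and only if $A=A_0+iFS\bar F^T$, where $A_0\in\fu(m)$, the matrix $S$ is
real symmetric, and $F$ is the matrix with the columns $f_j$. We have $\bar F^TF=1+i\vartheta$ with $\vartheta$
real, so
$$(\bar a+A)F=F(\bar a+iS-S\vartheta).$$
Therefore $\bar a+A$ preserves $L$ if and only if $S=(\im a)\id$. This is the condition on $\fk$. Finally, $\fk$
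is reductive and acts completely reducibly on $\Co^n/L\cong L^\bot$. By (F3), after a conjugation the cocycle
takes values in the invariants. This is the condition on $\varphi$. \qed

\medskip

{\bf Remark.} Each algebra in part 2 of \cite[Th. 3.1]{GLK} satisfies one of three conditions: $m=n$; or $a=0$ on
$\fk$; or $\re a=0$ on $\fk$, $\Gamma=\id_{\Co^l}$ and $\varphi=0$. The other algebras of Theorem \ref{ThLK} are
missing there. Those with $\varphi=0$ were found to be Berger algebras in \cite[Th. 5.1]{GLK} and were then
discarded in \cite[Th. 6.1]{GLK}. Some of them had appeared in the earlier list of \cite{Gthesis}. Those with
$\varphi\neq0$ are absent from \cite[Th. 5.1]{GLK} as well. An example is $n=1$, $L=\Real e_1$, $\fk=\Real(i,i)$,
$\varphi(i,i)=ie_1$.

\medskip

{\bf Example.} The weakly irreducible algebra
$$\g=\{(a,0,Z,t)\mid a,t\in\Real,\ Z\in i\Real\}\subset\su(1,2)$$
is excluded by \cite[Th. 6.1]{GLK}. We realize it without using the previous sections. On $\Co^3$ with the
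coordinates $v,z,u$, put $\mu=e^{i|u|^2}$. Choose analytic functions $\Phi,\Psi$ of $u,\bar u$ with
$\partial_{\bar u}\Phi=\mu^2$ and $\partial_{\bar u}\Psi=\mu|u|^4$, and take the potential
$$f=|z|^2+2\re(v\Phi+z\Psi).$$
Its complex Hessian, with the rows $\bar u,\bar z,\bar v$ and the columns $v,z,u$, is
$$H=\begin{pmatrix}\mu^2&0&0\\0&1&0\\0&0&\mu^{-2}\end{pmatrix}\begin{pmatrix}1&w&*\\0&1&w\\0&0&1\end{pmatrix},\qquad w=\frac{|u|^4}{\mu}.$$
Products of this shape form a group with the Lie algebra $\g\otimes\Co$. So the connection form $H^{-1}\partial H$
takes values in $\g\otimes\Co$, and the holonomy algebra at $0$ lies in $(\g\otimes\Co)\cap\fu(1,2)=\g$.

The matrix $C_u=H^{-1}\partial_uH$ vanishes at $0$. Its entries $(1,1)$ and $(1,2)$ are $2i\bar u$ and $(2u\bar
u^2+iu^2\bar u^3)/\mu$. The only non-zero entry of $C_v=H^{-1}\partial_vH$ is $2i\bar u$, at the position $(1,3)$.
Up to sign, the values of $\partial_{\bar u}C_u$, $\partial_u\partial^2_{\bar u}C_u$ and $\partial_{\bar u}C_v$ at
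$0$ are curvature endomorphisms or their covariant derivatives. They are linearly independent, so the holonomy
algebra equals $\g$.

\end{document}
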